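# No logarithmic gain in estimating Wasserstein distances

Claude

*Autonomous unpublished manuscript*

**Abstract.** For $d>2p$, the minimax risk of estimating $W_p(\mu,\nu)$ from $n$ samples on $[0,1]^d$ is known to lie between $(n\log n)^{-1/d}$ and the plug-in rate $n^{-1/d}$. Niles-Weed and Rigollet posed the problem of closing this gap. We prove the lower bound $c\,40^{-\log^*n}n^{-1/d}$, and the corresponding bound for the cost $W_p^p$. Thus the enlargement of the sample size from $n$ to $n\log n$, which occurs for entropy and total variation, fails for optimal transport. No estimator improves on the plug-in rate by a power of any fixed iterate of the logarithm. The proof applies moment matching recursively, at scales that grow like a tower.

## 1. Introduction

For a functional $F$ of two probability measures on $[0,1]^d$, let
$$R_n(F)=\inf_{\hat F}\sup_{\mu,\nu}\mathbb E\,|\hat F-F(\mu,\nu)|,$$
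where $\hat F$ sees $n$ independent samples from each measure. Fix $p\ge1$ and put $\alpha=\min(p,2)$. For $d>2p$, the best previous bounds are
$$(n\log n)^{-1/d}\lesssim R_n(W_p)\lesssim n^{-1/d},\qquad (n\log n)^{-\alpha/d}\lesssim R_n(W_p^p)\lesssim n^{-\alpha/d}.$$

The plug-in estimator attains the upper bounds. See [FG] for the first, and [CRLVP, MN, HSM] for the second, which holds whenever $d>2\alpha$. The first lower bound is due to Niles-Weed and Rigollet [NR]; see also [DNNR, L]. The second is due to Manole and Niles-Weed [MN]. The same gaps remain in the recent work of Kato and Wang [KW].

For entropy and total variation, optimal estimators do behave like plug-in estimators with $n\log n$ samples. Noting this, [NR] call closing the gap for $W_p$ "an interesting and fundamental question".

Let $\log^*n$ be the number of times the logarithm must be applied to $n$ to reach a value at most $1$.

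**Theorem 1.** There is $c=c(d,p)>0$ such that the following hold for all large $n$.

(a) If $d>2p$, then $R_n(W_p)\ge c\,40^{-\log^*n}\,n^{-1/d}$.

(b) If $d>2\alpha$, then $R_n(W_p^p)\ge c\,40^{-\log^*n}\,n^{-\alpha/d}$.

Both bounds hold even if $\nu$ is known to the estimator.

The factor $40^{\log^*n}$ grows more slowly than every positive power of $\log n$, of $\log\log n$, and so on. So the exponent of the logarithm in these minimax rates is zero. We do not determine whether the remaining factor can be removed. Our constants are very poor, and our hard instances are finitely supported.

**Method.** We start from the lower bound of Han, Jiao, Weissman and Wu [HJWW] for differential entropy, which builds on [LNS, CL, WY]. They tile the cube with independent blocks and place one of two moment-matched priors on each block. After Poissonization, the two priors are exponentially hard to distinguish in the number of matched moments. They match about $\log n$ moments in one step, and this costs a power of $\log n$ in the separation of the functional.

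Entropy is additive over blocks, but transport lets blocks interact. We use this to apply their step repeatedly, taking the hidden states of blocks at one scale as the variables whose moments are matched at a larger scale. Section 2 gives a cut problem in which very many moments can be matched at only constant loss. Sections 3 and 4 realize it within Euclidean transport. Section 5 shows that $\log^*n+1$ rounds suffice.

Throughout, $d\ge3$, and $c,C$ are positive constants depending only on $d,p$. We write $\operatorname{osc}_Lu=\max_Lu-\min_Lu$.

## 2. A cut problem with many matching moments

Two laws on $\{\pm1\}^X$ *match to order $D$* if they give the same expectation to every product of at most $D$ coordinates. For a family $\mathcal L$ of nonempty subsets of $X$, with repetitions allowed, and $b\in\{\pm1\}^X$, put
$$\Gamma(b)=\min_{u:X\to[-1,1]}\Big\{\operatorname*{avg}_{x\in X}\big(1-b(x)u(x)\big)+\operatorname*{avg}_{L\in\mathcal L}\operatorname{osc}_Lu\Big\}\in[0,1].$$

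**Proposition 2.** For all large $N$ there are $X,\mathcal L$ with $N/2\le|X|\le N$ and $\sum_L|L|\le N^2$, and laws $\pi_\pm$ on $\{b:\sum_xb(x)=0\}$, such that:

- $\pi_+$ and $\pi_-$ match to order $\exp((\log N)^{1/10})$;
- $\Gamma\le0.1$ on the support of $\pi_-$, and $\Gamma\ge0.4$ on the support of $\pi_+$.

*Proof.* Let $s$ be a large multiple of $4$. Put $k=2^s$ and $D=k^{1/4}$.

**Step 1: scalar priors.** We construct random variables $Y_\pm\in\{0,\dots,k\}$ with the same first $D$ moments and
$$\mathbb EY_\pm\le C,\qquad \mathbb P(Y_-\ne0)+\mathbb P(Y_+\ne1)\le C/D.\tag{1}$$
We use quadratically spaced nodes, as in [Š], followed by the change of measure used in [WY, HJWW].

On $T=\{0,1\}\cup\{2i^2:1\le i\le D\}$, the divided-difference weights $\prod_{t'\ne t}(t-t')^{-1}$ annihilate polynomials of degree at most $D$. Rescale them to weights $\lambda(t)$ with $\lambda(0)=1$. Then
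$$|\lambda(1)|=\prod_{i=1}^D\frac{2i^2}{2i^2-1},\qquad |\lambda(2i^2)|=\frac2{2i^2-1}\cdot\frac{D!^2}{(D-i)!(D+i)!}\le\frac2{2i^2-1},$$
so $\sum_t|\lambda(t)|\le C$.

Define $w(1+Dt)=\lambda(t)/(1+Dt)$ for $t\in T$, and $w(0)=-\sum_{j\ge1}w(j)$. Then $\sum_jw(j)j^a=0$ for $a=0,\dots,D$. Also $w(1)=1$, $\sum_{j\ge2}|w(j)|\le C/D$ and $\sum_jj|w(j)|\le C$. Take the normalized positive and negative parts of $w$ as the laws of $Y_+$ and $Y_-$.

**Step 2: the set system.** We use nearly orthogonal directions, as in the Ruzsa–Szemerédi graphs of [F+], obtained here from the designs of [NW].

Choose a prime $q\in[s^4,2s^4]$. For $i\le k$ and $l\le s$, let $A_{il}\subset\mathbb F_q^2$ be graphs of distinct polynomials of degree at most $s$. These sets have size $q$ and pairwise intersections of size at most $s$. Let $G=(\mathbb Z/2q\mathbb Z)^{\mathbb F_q^2}$, and for $x\in G$ define
$$\phi_{il}(x)=\sum_{a\in A_{il}}x_a,\qquad \chi_i(x)=\big(\mathbf 1\{q\le\phi_{il}(x)<2q\}\big)_{l\le s}\in\{0,1\}^s.$$
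Among any $2s$ of the sets $A_{il}$, each has a point belonging to none of the others. Hence, for uniform $x$, any $2s$ of the $\phi_{il}(x)$ are independent and uniform. In particular, the $\chi_i(x)$ are uniform and pairwise independent.

Our family consists of the sets
$$L(i,y)=\{y+v_{i\omega}:\omega\in\{0,1\}^s\},\qquad v_{i\omega}=\sum_l\omega_l\mathbf 1_{A_{il}},$$
for $i\le k$ and $y\in G$. Let $B_j(y)$ count the indices $l$ for which $\phi_{jl}(y)\bmod q$ lies in $\{q-s^2,\dots,q-1\}$. For uniform $y$,
$$\mathbb E\,2^{B_j(y)}=(1+s^2/q)^s=1+O(1/s).\tag{2}$$
Since $\phi_{jl}(v_{i\omega})$ equals $q\,\omega_l\mathbf 1\{i=j\}$ plus an integer in $[0,s^2]$:

- if $B_i(y)=0$, then $\chi_i(y+v_{i\omega})=\chi_i(y)\oplus\omega$;
- if $j\ne i$, then $\chi_j$ takes at most $2^{B_j(y)}$ values on $L(i,y)$.

**Step 3: the signs.** In state $\beta=\pm1$, choose independent sets $Z_1,\dots,Z_k\subset\{0,1\}^s$. Each has size distributed as $Y_\beta$ and is uniform given its size. Put
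$$b=\prod_{j\le k}b_j,\qquad b_j(x)=1-2\cdot\mathbf 1\{\chi_j(x)\in Z_j\}.$$
Given $|Z_j|$, the probability that $Z_j$ contains $a$ specified elements is a polynomial of degree $a$ in $|Z_j|$. So the two laws of $b_j$ match to order $D$. By independence over $j$, so do the two laws of $b$.

Let $(i,y)$ be uniform and independent of the $Z_j$. For $j\ne i$, the probability that $b_j$ is nonconstant on $L(i,y)$ is at most
$$\mathbb E\big[2^{B_j}\mathbf 1\{B_j\ge1\}\big]\cdot\mathbb EY_\beta/k=O(1/(sk)).$$
Thus, with probability $1-O(1/s)$, all $b_j$ with $j\ne i$ are constant on $L(i,y)$. In state $-1$, also $Z_i=\emptyset$ with probability $1-O(1/D)$. Taking $u=b$ gives $\mathbb E_-\Gamma=O(1/s)$.

In state $+1$, call $(i,y)$ *good* if $|Z_i|=1$, $B_i(y)=0$, $\chi_i(y)\notin Z_i$, and all $b_j$ with $j\ne i$ are constant on $L(i,y)$. The fraction $g$ of good pairs has expectation $1-O(1/s)$. For each good pair, choose $x\in L(i,y)$ with $Z_i=\{\chi_i(x)\}$. Then $b(x)=-b(y)$.

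Let $u$ attain $\Gamma(b)$, and put $e=1-bu=|b-u|\in[0,2]$. For a good pair,
$$2\le\operatorname{osc}_{L(i,y)}u+e(y)+e(x).$$
A given $(i,x)$ arises from at most $k$ values of $y$. Summing over good pairs and dividing by $k|G|$ gives
$$2g\le\Gamma(b)+\operatorname*{avg}_x\mathcal N(x)e(x),\qquad \mathcal N(x)=\#\{i:Z_i=\{\chi_i(x)\}\}.$$
Pairwise independence gives $\operatorname{avg}\mathcal N^2\le2$, and clearly $\operatorname{avg}e^2\le2\Gamma(b)$. By Cauchy–Schwarz, $2g\le\Gamma+2\sqrt\Gamma$. Since $\frac12+\sqrt2<2$, Jensen's inequality yields $\mathbb E_+\Gamma\ge1/2$ for large $s$.

**Step 4: making the separation sure.** Choose a prime $R\in[k,2k]$ and a uniformly random monic polynomial $P$ of degree $D$ over $\mathbb F_R$. For $a\in\mathbb F_R$, put $\xi_a=(P(a)+\zeta_a)/R$, where $P(a)\in\{0,\dots,R-1\}$ and the $\zeta_a$ are independent and uniform on $[0,1)$. Any $D$ of the $\xi_a$ are independent and uniform on $[0,1)$.

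Weil's bound [W] says that $|\sum_ae^{2\pi ihP(a)/R}|\le(D-1)\sqrt R$ for $h\ne0$ in $\mathbb F_R$. The Fourier coefficients of an interval in $\mathbb F_R$ have absolute sum $O(\log R)$. So the empirical distribution function of the $\xi_a$ is *always* within $O(D\log R/\sqrt R)=o(1)$ of the uniform one.

Order the sign vectors on $G$ by $\Gamma$, and let $b^{(a)}$ be the $\xi_a$-quantile of the law from Step 3. Then $\Gamma(b^{(a)})$ is a monotone $[0,1]$-valued function of $\xi_a$. Hence always
$$\operatorname*{avg}_a\Gamma(b^{(a)})=\mathbb E_\beta\Gamma+o(1).$$

Place the vectors $b^{(a)}$ and $-b^{(a)}$ on $2R$ disjoint copies of the set system. Repeat this whole configuration as many times as fits in $N$ points. The resulting vector sums to zero, its $\Gamma$-value is the average above, and its two laws match to order $D$.

Finally, $2R|G|\le e^{s^9}$ for large $s$. Take $s$ to be the largest multiple of $4$ with $e^{s^9}\le N$. Then $D\ge\exp((\log N)^{1/10})$ and $\sum_L|L|\le k^2|X|\le N^2$. ∎

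## 3. Templates

We now package the cut problem so that its output has the same form as its inputs.

On a finite graph, a *potential* is a function $U$ on the vertices with $|U(x)-U(y)|\le1$ on every edge. A *charge* is a function on the vertices with sum zero. A *dipole* is a charge $\delta_x-\delta_y$.

A *template* with *range* $a$ and *gain* $\gamma\ge0$ consists of a graph, a charge $\theta^0$, input dipoles $\partial_1,\dots,\partial_M$, an output dipole $\partial_0$, and laws $\pi_\pm$ on $\{\pm1\}^M$. For $\beta=\pm1$ and $b\in\operatorname{supp}\pi_\beta$, put
$$\vartheta=\theta^0+\sum_{i=1}^Mb_i\partial_i-\beta\gamma\,\partial_0,\qquad \Lambda(\beta,b)=\max_{U\text{ potential}}\langle\vartheta,U\rangle.$$
We require that, for every $t\in[-a,a]$, the maximum be attained by some $U$ with
$$\langle\partial_0,U\rangle=t,\qquad |\langle\partial_i,U\rangle|\le1\ \ (i\ge1),\qquad \operatorname{osc}U\le6a.\tag{3}$$

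For a large integer $N$, we use three templates of range $1$.

**Copying.** There are two vertices, no edges, and $N$ inputs equal to $\partial_0$. Take $\theta^0=0$, $b=(\beta,\dots,\beta)$ and $\gamma=N$. Then $\vartheta=0$ and $\Lambda=0$.

**Read-out with sign $\varsigma=\pm1$.** There is one edge $xy$, and there are $N$ inputs equal to $\delta_x-\delta_y$. The output sits on two further isolated vertices. Take $\theta^0=\varsigma N(\delta_x-\delta_y)$, $b=(\beta,\dots,\beta)$ and $\gamma=0$. Then $\Lambda=N|\beta+\varsigma|$.

**Hiding.** Take $X,\mathcal L,\pi_\pm$ from Proposition 2. Put $m=|X|$ and $\gamma=m/20\in[N/40,N/20]$.

A *clamp* of weight $\omega$ on a vertex set $L$ is a pair of new vertices with charges $\pm\omega$, each adjacent to all of $L$. It forces $\operatorname{osc}_LU\le2$. After optimizing over its two vertices, it contributes $\omega(2-\operatorname{osc}_LU)$.

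Start with the vertices $X\cup\{o,z,x_0,y_0\}$. Join $o$ and $z$ to all of $X$, and join $y_0$ to $o$. Put a clamp of weight $m/|\mathcal L|$ on each $L\in\mathcal L$, and a clamp of weight $\gamma$ on $\{x_0,z\}$. Let $\theta^0$ consist of the clamp charges plus
$$\tfrac38m(\delta_z-\delta_o)+\gamma(\delta_{y_0}-\delta_o).$$
The inputs are $\delta_x-\delta_o$ for $x\in X$. The output is $\delta_{x_0}-\delta_{y_0}$.

To verify (3), normalize $U(o)=0$ and fix $\tau=U(z)\in[-2,2]$. The remaining maximization splits into three parts.

- The values on $X$ range over an interval of length $2-|\tau|$. Since $b$ sums to zero, the inputs and the clamps on $\mathcal L$ contribute at best $2m+(1-|\tau|/2)\,m(1-\Gamma(b))$.
- The vertex $y_0$ contributes $(1+\beta)\gamma U(y_0)$, so $U(y_0)=1$ is optimal.
- The vertex $x_0$ and its clamp contribute $2\gamma-\gamma|U(x_0)-\tau|-\beta\gamma U(x_0)\le2\gamma-\beta\gamma\tau$. Equality holds when $0\le\beta(\tau-U(x_0))\le2$.

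It remains to maximize
$$\Big(\frac38-\frac\beta{20}\Big)\tau-\frac{1-\Gamma(b)}2\,|\tau|.$$
For $\beta=1$ we have $0\le(1-\Gamma)/2\le0.3<0.325$, so $\tau=2$. For $\beta=-1$ we have $(1-\Gamma)/2\ge0.45>0.425$, so $\tau=0$. In both cases $U(x_0)=1+t$ is optimal for every $t\in[-1,1]$. All values lie in $[-3,3]$, so (3) holds.

**Series composition.** Take $a$ copies of a template of range $1$, all fed the same vector $b$. Identify the negative output vertex of each copy with the positive output vertex of the next. The output dipoles telescope, and potentials on the copies can be glued by adding constants. This gives a template of range $a$, with the same gain and with value $a\Lambda$. Its laws match to the same order as before.

**Exponents.** If $p=1$, let $\sigma=r=2/3$. If $p>1$, let $r=0$ and fix a rational $\sigma\in(1,\alpha)$. In both cases
$$\sigma<\min(p,2),\qquad r<1,\qquad r+\sigma>1.\tag{4}$$
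Call $\ell$ *allowed* if it is a sufficiently large power of $2^{q_0}$, where $q_0$ is the denominator of $\sigma$.

An *$\ell$-template* is one of the three templates with $N=\ell^{d-\sigma}$, composed in series $a=\ell^\sigma$ times. It has at most $\ell^{3d}$ vertices and edges, and
$$M\le\ell^d,\qquad \|\theta^0\|_1+\gamma+\Lambda\le C\ell^d.\tag{5}$$

## 4. Realizing templates by optimal transport

### Circuits

A *circuit* is a finite graph whose vertices, called *sites*, are points of $\mathbb R^d$. Each edge $e$ is parallel to a coordinate axis, has a capacity $w_e>0$, and is declared either a *wire* or a *gap*. The *bodies* of the circuit are its sites and the closed balls having a wire as a diameter. We require that no site lie in the interior of such a ball.

A *flow* is a function $J(x,y)=-J(y,x)$ on the edges with $|J(x,y)|\le w_{xy}$. Put
$$\operatorname{div}J(x)=\sum_yJ(x,y),\qquad \kappa(J)=\sum_{\text{gaps }xy}|J(x,y)|\,|x-y|^p.$$

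A function $u$ on the sites that agrees at the two ends of every wire assigns a value to each body. We say that such a $u$ *certifies* $J$ if $u(x)-u(y)=|x-y|^p$ on every gap with $J(x,y)>0$, and
$$|u(B)-u(B')|\le\operatorname{dist}(B,B')^p\quad\text{for all bodies }B,B'.\tag{6}$$

The circuit determines two measures of equal mass,
$$\mu^0=\sum_{\text{edges }xy}w_{xy}(\delta_x+\delta_y),\qquad \nu=\sum_{\text{wires }xy}2w_{xy}\,\delta_{(x+y)/2}+\sum_{\text{gaps }xy}w_{xy}(\delta_x+\delta_y),$$
and a number $A=\sum_{\text{wires }xy}2w_{xy}(|x-y|/2)^p$.

**Lemma 3.** If $u$ certifies $J$, then the optimal cost of transporting $\mu^0+\operatorname{div}J$ to $\nu$, for the cost $|x-y|^p$, is $A+\kappa(J)$.

Suppose also that all edges have length at most $S$ and $\operatorname{osc}u\le S^p$. Then some optimal plan moves mass by at most $S$ and is also optimal for the cost $\min(|x-y|^p,2S^p)$. Both statements persist if the same atom at a site is added to the two measures.

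*Proof.* On a wire $xy$, send $w+J(x,y)$ from $x$ and $w-J(x,y)$ from $y$ to the midpoint. On a gap with $J=J(x,y)\ge0$, keep $w$ at $x$, keep $w-J$ at $y$, and send $J$ from $x$ to $y$. Leave any common atom in place. This plan has the required marginals and cost.

By weak duality, it suffices to check that every pair $(x,z)$ used by the plan satisfies
$$u(v)-|v-z|^p\le u(x)-|x-z|^p\quad\text{for all sites }v.\tag{7}$$
If $z=x$, or if mass moves across a gap $xz$, the right side is $u(z)$, and (7) follows from (6). If $z$ is the centre of a wire ball $B$, then $|v-z|=|x-z|+\operatorname{dist}(v,B)$. So $|v-z|^p\ge|x-z|^p+\operatorname{dist}(v,B)^p$, and (7) again follows from (6).

For the truncated cost, use in addition that $u(v)-2S^p\le u(x)-|x-z|^p$. ∎

### Devices

The *terminals* $s^\pm$ of an axis-parallel cube are the centres of its two faces normal to $e_1$.

A *device* with parameters $(S,V,I)$ is a fixed circuit together with a random flow $J$ for each state $\beta=\pm1$. Its bodies lie in a cube of side $S$, and the terminals of that cube are sites. Every realization must satisfy two conditions.

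**(D1)** The measure $\mu=\mu^0+\operatorname{div}J+\beta I(\delta_{s^+}-\delta_{s^-})$ is nonnegative.

**(D2)** For every $t\in[-V,V]$, some $u$ certifies $J$ and satisfies $u(s^+)-u(s^-)=t$ and $\operatorname{osc}u\le8V$. Moreover, (6) still holds when the two terminal faces are counted as bodies with values $u(s^\pm)$.

Informally, the device drives a current $\beta I$ against any voltage in $[-V,V]$. Its *mass*, the total mass of $\mu$, is deterministic. Its *leak* $\varepsilon$ is the total variation distance between the laws, in the two states, of a Poisson process with the random intensity $\mu$.

The next lemma lets us wire devices together. As in [KB], three dimensions suffice to avoid crossings.

**Lemma 4.** Given an $\ell$-template and $S>0$, there is a mesh $h\in[S\ell^{-C},S]$ for which the following exist in the lattice $h\mathbb Z^d$:

- a lattice cube $Q_0$ of side $(\ell+1)S$, with disjoint lattice cubes $Q_1,\dots,Q_M$ of side $S$ in its interior;
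- pairwise disjoint connected unions of lattice edges $K_v\subset Q_0$, one for each template vertex $v$;
- pairwise disjoint lattice edges, called *bridges*, one joining $K_v$ to $K_{v'}$ for each template edge $vv'$.

If $\partial_i=\delta_x-\delta_y$, where $0\le i\le M$, then the terminals $s^+,s^-$ of $Q_i$ lie in $K_x,K_y$ respectively. Apart from these terminals, the sets $K_v$ and the bridges avoid $\partial Q_0,Q_1,\dots,Q_M$. An edge of $K_v$ that touches a bridge is collinear with it.

*Proof.* Let $E=\ell^{3d}+1$, which is odd. Divide $Q_0$ into cubical cells of side $S/((\ell+1)E)$. Along each axis, alternate $\ell+1$ corridors of $E$ cells with $\ell$ intervals of length $S$. The products of these intervals are $\ell^d$ cubes, among which we choose $Q_1,\dots,Q_M$. Call the cells outside all $\ell^d$ cubes *free*. The free cells are connected under face adjacency.

Every $Q_i$ is an odd number of cells wide, so each terminal is the centre of a face of a free cell. Reserve that cell for the corresponding template vertex. For each template edge $vv'$, reserve two more free cells adjacent in direction $e_1$, one for $v$ and one for $v'$. There is room along an edge of $Q_0$ to make all reserved cells distinct.

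Choose $h$ so that each cell has side $2Eh$. Use local coordinates in $[0,2E]^d$ within each cell, and number the template vertices by integers in $[1,E-1]$. The *hub* of $v$ in a cell is $(v,\dots,v)$. The *grid* of $v$ consists of the segments joining its hubs in adjacent free cells.

To form $K_v$, start with its grid. In each cell reserved for $v$, add a path from the hub to the centre $(E,\dots,E)$, changing the coordinates one at a time in order. In a terminal cell, continue straight from the centre to the terminal. For the two cells of a template edge, join the centres by a segment. Declare one lattice edge of this segment that touches the common face to be the bridge, and add the two remaining parts to the corresponding sets.

Every point of $K_v$ has at most one local coordinate outside $\{v,E\}$. Every point of the grid of $v'\ne v$ has at least $d-1\ge2$ local coordinates equal to $v'$. So $K_v$ misses all other grids. The added pieces of different sets lie in different reserved cells and are disjoint. The remaining assertions are immediate from the construction. ∎

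**Lemma 5.** There is a constant $C_1$ with the following property. Given an $\ell$-template and a device $(S,V,I)$ with $I>0$ and
$$\ell^{C_1}\max(V^{1/p},S^r)\le S,\tag{8}$$
there is a device with parameters $((\ell+1)S,\ \ell^\sigma V,\ \gamma I)$.

In state $\beta$, it draws $b\sim\pi_\beta$ and runs $M$ translates of the given device independently in states $b_1,\dots,b_M$. Its measure and flow satisfy
$$\mu'=\mu^{\rm fix}+\sum_i\mu_i,\qquad \kappa(J')=\sum_i\kappa(J_i)+IV\Lambda(\beta,b).\tag{9}$$
Here $\mu^{\rm fix}\ge0$ is deterministic, is the same in both states, and has mass at most $\ell^{C_1}IS^{1-r}$. All new wires have length at most $S^r$.

*Proof.* Apply Lemma 4 and put $a=\ell^\sigma\ge8$. If $C_1$ is large, (8) gives
$$8aV\le(h/2)^p,\qquad S^r\le h/2.\tag{10}$$

*The circuit.* Put a translate of the given circuit in each $Q_i$, $i\ge1$. In the middle of each bridge put a gap of length $V^{1/p}$, and add the two leftover pieces to the adjacent sets $K_v$. Cut each lattice edge or leftover piece of each $K_v$ into at most $2S^{1-r}$ wires of length at most $S^r$. Give all new edges capacity $I\ell^{d+1}$. Since $Q_0$ has at most $\ell^C$ lattice edges, the added mass is as claimed.

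New balls have radius at most $h/4$. Their interiors meet no other lattice edge and none of $\partial Q_0,Q_1,\dots,Q_M$. The interiors of old balls lie in the interiors of the $Q_i$. So we have a circuit whose bodies lie in $Q_0$.

*The flow.* By linear programming duality, there is an antisymmetric function $\tilde J$ on the template edges with $\operatorname{div}\tilde J=\vartheta$ and $\sum_e|\tilde J(e)|=\Lambda$. Every maximizing potential satisfies $U(x)-U(y)=1$ whenever $\tilde J(x,y)>0$. Put $I\tilde J$ on the new gaps.

Lift $\vartheta$ to the sites by placing $\theta^0(v)$ at a fixed site of $K_v$ and placing $\partial_i$ on the terminals of $Q_i$. On each $K_v$, the difference between $I\vartheta$ and the divergence of the gap flow sums to zero. By (5), its $\ell^1$ norm is at most $CI\ell^d$. It can therefore be routed along a spanning tree of the wires of $K_v$ within their capacities.

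The flow on the new edges now has divergence $I\vartheta$. Let $J'$ consist of this flow and the flows $J_i$. Then
$$\operatorname{div}J'+\beta\gamma I\partial_0=I\theta^0+\sum_i(\operatorname{div}J_i+b_iI\partial_i).$$
This gives (9), where $\mu^{\rm fix}$ is $I\theta^0$ plus the contribution of the new edges to $\mu^0$. It is nonnegative by (5), so (D1) holds.

*The certificate.* Given $|t|\le aV$, choose a maximizer $U$ as in (3) with $\langle\partial_0,U\rangle=t/V$. Set $u=VU(v)$ on $K_v$. In $Q_i$, use (D2) with terminal difference $V\langle\partial_i,U\rangle$, adding a constant so that the terminal values agree. The required equality holds on all gaps, and $\operatorname{osc}u\le6aV+16V\le8aV$.

It remains to check (6). Give each body a *carrier*: the cube $Q_i$ for an old body, its lattice edge for a new body, and the face itself for a terminal face of $Q_0$. Disjoint carriers are at distance at least $h$. Their bodies are then at distance at least $h/2$, and (10) gives (6). If the carriers meet, there are four cases.

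1. Both are the same $Q_i$. Then (D2) for the given device applies.
2. Both are lattice edges. The values agree unless the bodies lie on opposite sides of a gap, centred on its line. In that case their distance is at least $V^{1/p}$ and their values differ by at most $V$.
3. One is a terminal face of $Q_0$. Then the values agree.
4. One is $Q_i$, and the other is a lattice edge ending at its terminal $s$. The new body has value $u(s)$ and lies on the outer side of the hyperplane of that terminal face. Its distance from the old body is at least the distance from the old body to the face. So the last clause of (D2) applies.

This proves (D2) for the new device. ∎

**Lemma 6.** In Lemma 5, the leaks satisfy $\varepsilon'\le M\varepsilon$. If $\pi_\pm$ match to order $D\ge1$ and $M\varepsilon\le1$, then $\varepsilon'\le(M\varepsilon)^D$.

*Proof.* Let $P_\pm$ be the two process laws of the given device. By (9), $\varepsilon'$ is at most the total variation distance between the two mixtures $\mathbb E_{b\sim\pi_\pm}\bigotimes_iP_{b_i}$. Any two of these product measures are within $M\varepsilon$ of each other, which gives the first bound.

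For the second, write $P_\pm=\bar P\pm\Delta$, so that $\|\Delta\|_1=\varepsilon$, and expand the products. Terms with at most $D$ factors $\Delta$ cancel between the two mixtures. Hence
$$\varepsilon'\le\sum_{i>D}\binom Mi\varepsilon^i\le(M\varepsilon)^D\sum_{i\ge2}\frac1{i!}\le(M\varepsilon)^D.\qquad∎$$

## 5. The iteration

Write $\rho=40^{-\log^*n}$.

**Proposition 7.** For all large $n$ there is a device with parameters $(S,V,0)$ such that:

- $S\le n^{1/(25d)}$ and $8V\le S^p$;
- its mass, and every value of $\kappa(J)$, are at most $CS^d$;
- its leak is at most $n^{-2}$;
- $|\mathbb E_+\kappa(J)-\mathbb E_-\kappa(J)|\ge c\rho S^d$.

If $p>1$, all its wires have length at most $1$.

*Proof.* Fix a small $\eta\le1/4$ and then a large $S_0$, both depending only on $d,p$. Put $V_0=S_0^\sigma$ and $I_0=S_0^{-d}/2$. The initial device is a single gap of capacity $I_0$ joining the terminals, with $J=0$. Its measure is an atom of mass $2I_0$ at one of the two terminals, so $\varepsilon_0\le S_0^{-d}$.

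At step $j$, let $\ell_j$ be the largest allowed integer not exceeding $S_j^\eta$, and apply Lemma 5. Use the hiding template if $\varepsilon_j>S_j^{-2d}$, and the copying template otherwise. At the first $j$ with $S_j\ge n^{1/(100d)}$, use the hiding template regardless. Then make one read-out step and stop.

*Size and mass.* Inductively, $V_j\le S_j^\sigma$ and $I_j\le S_j^{d-\sigma}$. By (4), condition (8) holds if $\eta$ is small, and $8V_j\le S_j^p$. Also $2S_j\le S_{j+1}\le S_j^{3/2}$, which gives the bound on the final side.

The mass added at step $j$ is at most $S_j^{C_1\eta+d+1-r-\sigma}\le S_j^{d-\eta}$, again by (4). So the ratio of mass to volume increases by at most $S_j^{-\eta}$ at step $j$, and it stays bounded.

*Leak.* We claim that $\varepsilon_j\le S_j^{-d}$ before every step. A copying step gives $\varepsilon_{j+1}\le\ell_j^dS_j^{-2d}\le S_{j+1}^{-d}$. At a hiding step, $M\varepsilon_j\le S_j^{-2}$. By Proposition 2, the laws match to order
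$$D_j=\exp\big((\log S_j)^{1/11}\big),$$
since $S_0$ is large. Lemma 6 gives
$$\varepsilon_{j+1}\le S_j^{-2D_j}\le S_{j+1}^{-d}.\tag{11}$$
This proves the claim. For large $n$, (11) also shows that the leak is at most $n^{-3}$ after the last hiding step. It is therefore at most $n^{-2}$ after read-out.

*Number of hiding steps.* Let $j<j'$ be consecutive hiding steps, neither of them the last one. By (11) and Lemma 6,
$$S_{j'}^{-2d}<\varepsilon_{j'}\le S_{j'}^{d}\,S_j^{-2D_j}.$$
Hence $\log S_{j'}\ge D_j$. The numbers $y_j=(\log S_j)^{1/22}$, which we may assume are at least $22$, thus satisfy $y_{j'}\ge e^{y_j^2/22}\ge e^{y_j}$. So there are at most $\log^*n+1$ hiding steps in all.

*Cost and separation.* Since $\sum_j1/\ell_j\le C$, we have $\prod_{i<j}\ell_i\asymp S_j$. A copying step multiplies $IV$ by $\ell_j^d$. A hiding step multiplies it by a number in $[\ell_j^d/40,\ell_j^d/20]$. After $H$ hiding steps, and before read-out, we therefore have
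$$c\,40^{-H}S_j^d\le I_jV_j\le20^{-H}S_j^d.\tag{12}$$

Copying steps add no cost. By (5), (9) and (12), any other step increases the maximum of $\kappa/S_j^d$ by at most $C\,20^{-H}$. These increments are summable.

Let $(S_j,V_j,I_j)$ be the device entering read-out, and let $\bar\kappa_\pm$ be its expected costs. By (9), the final device satisfies
$$\mathbb E_+\kappa-\mathbb E_-\kappa=\ell_j^d\,(\bar\kappa_+-\bar\kappa_-+2\varsigma I_jV_j).$$
For one choice of $\varsigma$, the absolute value is at least $2\ell_j^dI_jV_j\ge c\rho S^d$, by (12).

The assertion about wires holds because $r=0$ when $p>1$. ∎

## 6. Proof of Theorem 1

**The priors.** Take the device of Proposition 7, and let $B=\lceil n^{1/d}/S\rceil^d$. Then $n^{24/25}\le B\le n$ and $BS^d\asymp n$. Place $B$ copies at mutual distance at least $S$ in $[0,4n^{1/d}]^d$, and run them independently in a common state $\beta$. Add a fixed common atom at one site so that both measures have mass $C_2n$, for a constant $C_2\ge2$.

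Shift a certificate of each copy to take values in $[0,8V]$. Since $8V\le S^p$, these together certify the combined flow, and Lemma 3 applies.

Divide masses by $C_2n$ and lengths by $4n^{1/d}$. We obtain a fixed probability measure $\nu$ on $[0,1]^d$ and two priors for a probability measure $\mu$, with
$$W_p^p(\mu,\nu)=\frac{BA+\sum_{i=1}^B\kappa(J_i)}{C_2n\,(4n^{1/d})^p}.\tag{13}$$

**Separation.** The expectations of (13) in the two states differ by at least $c\rho\,n^{-p/d}$. Its standard deviation is at most $CB^{-1/2}n^{-p/d}=o(\rho\,n^{-p/d})$. By Chebyshev's inequality, there are intervals $T_+,T_-$ at distance at least $c\rho\,n^{-p/d}$ such that, in state $\beta$, $W_p^p\in T_\beta$ with probability $1-o(1)$.

If $p>1$, all wires have length at most $1$. Then $A\le CS^d$, and (13) gives
$$W_p(\mu,\nu)\le Cn^{-1/d}\tag{14}$$
for every realization. By the mean value theorem, the corresponding values of $W_p$ are separated by at least $c\rho\,n^{-1/d}$. For $p=1$ this separation is immediate.

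**Indistinguishability.** The laws of a Poisson process with intensity $C_2n\mu$ in the two states are within $Bn^{-2}\le1/n$ in total variation. Its number of points is Poisson with mean $C_2n$, whatever $\mu$ is. Conditionally on there being at least $n$ points, $n$ of them chosen at random form an i.i.d. sample from $\mu$. So the two laws of an $n$-sample are within $2/n$.

An estimator whose risk is below one tenth of the separation would, by Markov's inequality, identify the state with probability at least $4/5-o(1)$. This is impossible. Samples from the fixed measure $\nu$ carry no information about the state. This proves (a), and also (b) for $p\le2$.

**Part (b) for $p>2$.** Here $d\ge5$. Following the translation idea of [MN], we reduce to the priors just constructed for exponent $2$.

Let $f(v)=|e_1/2+v|^p$. Its Hessian at $0$ is diagonal and positive definite. Take $\Phi$ to be a small multiple of $(\nabla^2f(0))^{-1/2}$, so that $\Phi[0,1]^d\subset[0,1/2]^d$. Then
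$$f(\Phi v)=f(0)+\langle g,v\rangle+c_0\psi(v),$$
where $c_0>0$, $\psi$ is convex, and $\psi(v)=|v|^2+O(|v|^3)$ near $0$.

Let $\mu'$ and $\nu'$ be the images of $\mu$ and $\nu$ under $x\mapsto\Phi x$ and $y\mapsto e_1/2+\Phi y$. Then
$$W_p^p(\mu',\nu')=f(0)+\Big\langle g,\int y\,d\nu-\int x\,d\mu\Big\rangle+c_0\mathcal T_\psi(\mu,\nu),$$
where $\mathcal T_\psi$ is the optimal transport cost for $\psi(y-x)$.

Put $\delta=S/(4n^{1/d})\le n^{-24/(25d)}$. The plan of Lemma 3 moves mass by at most $\delta$, so $\mathcal T_\psi\le(1+C\delta)W_2^2$. Since $\psi$ is nondecreasing along rays from $0$, we have $\psi(v)\ge(1-C\delta)\min(|v|^2,2\delta^2)$. The second part of Lemma 3 then gives $\mathcal T_\psi\ge(1-C\delta)W_2^2$. By (14),
$$|\mathcal T_\psi-W_2^2|\le C\delta\,n^{-2/d}.$$

The sample mean estimates $\int x\,d\mu$ with expected error $O(n^{-1/2})$. Both errors are $o(\rho\,n^{-2/d})$. Hence an estimator of $W_p^p(\mu',\nu')$ with risk $\mathcal R$ yields an estimator of $W_2^2(\mu,\nu)$ with risk $\mathcal R/c_0+o(\rho\,n^{-2/d})$ on the support of the priors. The bound for exponent $2$ gives $\mathcal R\ge c\rho\,n^{-2/d}$. ∎
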